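\documentclass[11pt]{article}

\usepackage{geometry}
\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\bb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\abs}[1]{\lvert #1 \rvert}

\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\med}{med}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\spn}{span}

\theoremstyle{definition}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}

\numberwithin{equation}{section}

\title{The extension space conjecture holds in rank four\\ and fails in rank five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the extension space of every realizable oriented matroid of rank four is homotopy equivalent to the $3$-sphere. In every rank at least five, we construct a realizable oriented matroid whose extension space is disconnected. This determines the ranks in which the extension space conjecture is true. In particular, a $d$-dimensional zonotope with at most $d+4$ generators has a connected flip graph, and this bound is sharp. The proof in rank four uses a shortening process for polyhedral surfaces.
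\end{abstract}

\section{Introduction}

Let $Z$ be a zonotope of dimension $d$ with $d+r$ generators. Its nontrivial zonotopal tilings form a poset under refinement, and the \emph{generalized Baues problem} \cite{BKS94,Rei99} asks whether this poset has the homotopy type of $S^{r-1}$. The minimal elements are the tight tilings. They are the vertices of the \emph{flip graph} of $Z$, in which two of them are adjacent if they are the only proper refinements of some tiling. By the Bohne--Dress theorem, the same poset describes the one-element extensions of a realizable oriented matroid of rank $r$. Its order complex is the \emph{extension space} of that oriented matroid, and the prediction that it is a homotopy $(r-1)$-sphere is the \emph{extension space conjecture}.

Sturmfels and Ziegler \cite{SZ93} proved the conjecture for strongly Euclidean oriented matroids, which include those of rank at most three or corank at most two. In rank four their argument no longer applies: Santos \cite{San01} found realizable examples that are not strongly Euclidean, and Mn\"ev and Richter-Gebert \cite{MR93} found non-realizable ones with disconnected extension space. Liu gave the first zonotope with disconnected flip graph \cite{Liu16a}, and then disproved the conjecture with an example of corank three and rank estimated at $10^5$ \cite{Liu16b}. This settled the dependence on corank. To our knowledge the dependence on rank remained open, and even connectivity was unknown in rank four. (The recent counterexamples of Gu and Knauer \cite{GK26} concern mutations of arbitrary uniform oriented matroids, rather than extensions of a fixed realizable one.)

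Our main result is that the conjecture is true in rank four (Theorem~\ref{main1}), with no general position assumption. Our second result is that it fails in every rank $r\ge5$, where the extension space can be disconnected (Theorem~\ref{main2}). Thus the conjecture holds in rank $r$ exactly when $r\le4$, and the same threshold governs the connectivity of flip graphs of zonotopes. We also obtain $D$-dimensional polytopes with $D+6$ vertices whose triangulations are not connected by flips. For comparison, the flip graph of $D+4$ points is always connected \cite{AS00}.

In rank four, we draw an extension as a polyhedral $2$-sphere in $S^3$ and repeatedly cut off its convex corners, shortening its intersections with the planes of the arrangement. The process converges to a saddle surface, and we show that such a surface meets two of the planes in great circles. These circles tell us toward which real plane the extension can be swept. Minimizing the length of a surface inside a $2$-skeleton is an idea of Jaco and Rubinstein \cite{JR88}, and the last step is a variant of the sweeping in \cite{SZ93}. Our lemma on saddle surfaces is a polyhedral relative of Panina's results on great semicircles in saddle spheres \cite{Pan10}; see also \cite{GMT23}. In higher rank we follow the principle of \cite{Liu16a,Liu16b} and look for signs which block one another cyclically, but the construction is different and uses no probability.

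Section 2 recalls extensions and their relation to tilings. Section 3 introduces the surfaces and the moves which shorten them. Section 4 treats rank four, and Section 5 treats higher rank. Some technical proofs are postponed to the appendix, Section 6.

\section{Extensions and zonotopal tilings}

Our reference for oriented matroids is Bj\"orner et al.\ \cite{BLSWZ}.

\subsection{Extensions}

Let $\mc A$ be a finite set of linear hyperplanes in $\bb R^r$ with intersection $\{0\}$. We identify a subspace with its trace on $S^{r-1}$, so that $\mc A$ divides the sphere into convex cells. A \emph{line} is a great circle that is an intersection of members of $\mc A$, and a \emph{vertex} is a $0$-cell. A \emph{form} is a linear functional. We use the same letter for a hyperplane and for a unit form defining it.

\begin{defn}
An \emph{extension} of $\mc A$ is a function $\sigma$ from the vertices to $\{+,0,-\}$, not identically zero, whose restriction to each line is the sign of some form. The extensions make up a poset $\mc E$, in which $\sigma\preceq\tau$ if $\sigma(v)\in\{0,\tau(v)\}$ for every vertex $v$.
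\end{defn}

By a theorem of Las Vergnas \cite[Thm.\ 7.1.8]{BLSWZ}, $\mc E$ is the poset of one-element extensions of the oriented matroid of $\mc A$, by an element that is neither a loop nor a coloop, ordered by weak maps. Its order complex $\abs{\mc E}$ is the extension space.

\begin{prop}\label{basis}
Let $\sigma$ be an extension and let $b_1,\dots,b_r\in\mc A$ be independent. Then $\sigma$ does not vanish on all vertices of the subarrangement $\{b_1,\dots,b_r\}$. If it vanishes on those lying in $b_1$, then $\sigma=\pm\sign b_1$.
\end{prop}

\begin{proof}
The values at these vertices give the fundamental circuit of the new element with respect to the basis $b_1,\dots,b_r$. If all are zero, the new element is a loop. If those in $b_1$ are zero, it is parallel or antiparallel to $b_1$.
\end{proof}

\subsection{The extension space}

Give $\mc E$ the topology whose open sets are the upper ideals. Pointwise comparable continuous maps into $\mc E$ are homotopic. By McCord's theorem \cite{McC66}, the map $\mu:\abs{\mc E}\to\mc E$ taking a point to the largest element of its supporting chain is a weak homotopy equivalence. There is also a continuous map $\iota:S^{r-1}\to\mc E$, taking a unit form $h$ to $\sign h$.

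\begin{prop}\label{criterion}
If $\mu$ is homotopic to a map that factors through $\iota$, then $\iota$ is a weak homotopy equivalence, and $\abs{\mc E}\simeq S^{r-1}$.
\end{prop}

\begin{proof}
The hypothesis shows that $\mc E$ is connected and that $\iota$ is surjective on homotopy groups. By Proposition~\ref{basis}, restriction to a basis maps $\mc E$ to the poset of nonzero sign vectors of length $r$. Its composite with $\iota$ sends a point of the sphere to its orthant, and is a weak equivalence. So $\iota$ is also injective on homotopy groups.
\end{proof}

\subsection{Zonotopal tilings}\label{sec:tilings}

Let $Z$ be the zonotope generated by a Gale dual of the forms in $\mc A$. It has $\abs{\mc A}$ generators and dimension $\abs{\mc A}-r$. The Bohne--Dress theorem and oriented matroid duality identify $\mc E$, with its order reversed, with the poset of nontrivial zonotopal tilings of $Z$; see \cite{HRS00,Rei99}. Up to loops and parallel elements in the dual, which do not affect $\mc E$, every zonotope arises in this way.

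The tight tilings correspond to the maximal extensions. These are the extensions without zeros, since zeros can be filled in using a generic form. Two maximal extensions that differ at only one antipodal pair of vertices are joined by a flip.

\section{Nets and their surfaces}

In this section and the next, $r=4$, and we call the members of $\mc A$ \emph{planes}. Let $\Gamma\subset S^3$ be the union of the lines.

\subsection{Nets}

\begin{defn}
A \emph{net} is a function $x:\Gamma\to\{+,0,-\}$, not identically zero, whose restriction to each line is the sign of some form. Its restriction to the vertices is an extension $\sigma_x$. A line is \emph{null} if $x$ vanishes on it. On any other line $x$ has two antipodal zeros, called \emph{marks}. The \emph{nodes} of $x$ are its marks and the vertices on its null lines. We call $x$ \emph{special} if $x=\pm\sign b$ for a plane $b$.
\end{defn}

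Proposition~\ref{basis} has three consequences. Any two null lines meet. Every vertex lies on a line that is not null. A net with two null lines in one plane is special.

We topologize the set $X$ of nets by declaring $\{y:y=+\text{ on }K\}$ to be open for each compact $K\subseteq\Gamma$. Thus $y$ is close to $x$ when $\sigma_y\succeq\sigma_x$ and, on each line not null for $x$, the marks of $y$ are close to those of $x$. A family $(x_\lambda)$ is continuous exactly when $\{(\lambda,p):x_\lambda(p)=+\}$ is open.

Call a continuous family of nets indexed by $\lambda\in\abs{\mc E}$ \emph{admissible} if $\lambda\mapsto\sigma_{x_\lambda}$ is homotopic to $\mu$. Such a family exists. Indeed, a point $\lambda$ is a convex combination of a chain of extensions, and hence a real function on the vertices. Extend this function linearly over the cone on each edge of $\mc A$, and let $x_\lambda$ be its sign. Then $\sigma_{x_\lambda}=\mu(\lambda)$.

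\subsection{Curves and surfaces}

By the topological representation theorem \cite[Chapter 5]{BLSWZ}, $\sigma_x$ is represented by an antipodally symmetric pseudosphere. This pseudosphere cuts in two each cell having vertices of both signs, and contains each cell all of whose vertices are zeros. We draw it using straight pieces.

Let $b$ be a plane on which $x$ is not identically zero. Each $2$-cell in $b$ that is cut has exactly two nodes on its boundary, and we join them by a geodesic arc. These arcs and the edges of null lines are called \emph{chords}. The chords in $b$ form an antipodally symmetric simple closed polygon $C_b=C_b(x)$, which separates the positive part of $\Gamma\cap b$ from the negative part. If $b$ contains a null line, then $C_b$ is that line. Any other line in $b$ is crossed by $C_b$ at its two marks and is otherwise disjoint from it.

Suppose $x$ is not special. On the boundary of each chamber that is cut, the chords form a polygon not contained in any facet. The normalized sum of its nodes, called the \emph{center}, is therefore an interior point of the chamber. We cone the polygon from the center. These cones make up an embedded, antipodally symmetric, triangulated $2$-sphere $\Sigma_x$. It meets each plane $b$ in $C_b$, and crosses $b$ there.

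\begin{prop}\label{length}
The curve $C_b$ and its length $\len_b$ vary continuously on the open set of nets for which they are defined. We have $\len_b\ge2\pi$, with equality only for great circles. For every $\delta>0$ there is $\eta>0$ such that, if $\len_b<2\pi+\eta$, then $\abs{k}<\delta$ on $C_b$ for some unit form $k$ on $b$.
\end{prop}

\begin{proof}
Let $y\to x$; we may assume that $\sigma_y$ is fixed. If $x$ has no null line in $b$, each chord of $y$ in $b$ tends to a chord or node of $x$, and each chord of $x$ is the limit of exactly one of them. If $C_b(x)$ is a null line, then $C_b(y)$ passes close to its vertices in order, and between two consecutive ones it has at most one further node, which lies on that line. This gives continuity.

An arc between antipodal points has length at least $\pi$, with equality only for a great semicircle. Applying this at every point of $C_b$ gives the second assertion. The third follows by the Arzel\`a--Ascoli theorem.
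\end{proof}

\subsection{Convex nodes}

A node $z$ of a nonspecial net is \emph{convex} if some form vanishes at $z$ and is negative at all nodes joined to $z$ by a chord. A nonspecial net with no convex node is a \emph{saddle net}. A form on $b$ is \emph{tame} for $x$ if it changes sign at most twice around $C_b$.

If $\ell\subset b$ is a line that is not null, then all forms close to one defining $\ell$ in $b$ are tame, and each has just two zeros on $C_b$. This is because the two neighbors of a mark of $\ell$ lie strictly on opposite sides of $\ell$.

The next proposition, proved in the appendix, says that convex nodes can be cut off continuously.

\begin{prop}\label{moves}
There are continuous maps $T_1,T_2,\dotsc:X\to X$ such that every nonspecial net fixed by all of them is a saddle net. Each $T_j$ is obtained from the identity by a homotopy with the following properties.
\begin{enumerate}
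\item Special nets stay fixed, and the set of null lines of a net does not change.
\item Each $\len_b$ is nonincreasing, and decreases strictly whenever $C_b$ changes.
\item Tame forms remain tame.
\end{enumerate}
\end{prop}

\section{Extension spaces in rank four}

\begin{thm}\label{main1}
The extension space of every realizable oriented matroid of rank four is homotopy equivalent to $S^3$.
\end{thm}

We will deform an admissible family twice: first until every net has two nearly straight curves, and then until every net is nearly linear.

\subsection{Saddle nets}\label{sec:saddle}

\begin{lem}\label{saddle}
If $x$ is a saddle net, then $C_b$ is a great circle for at least two planes $b$.
\end{lem}

We use the following form of Hopf's Umlaufsatz.
\begin{itemize}
\item[(U)] Suppose an embedded polygonal path in $\bb R^2$ begins and ends with unbounded rays, traveled in directions $\xi_-$ and $\xi_+\ne-\xi_-$. Then its turning angles add up to the angle in $(-\pi,\pi)$ from $\xi_-$ to $\xi_+$.
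\end{itemize}

\begin{proof}[Proof of Lemma~\ref{saddle}]
Write $\Sigma=\Sigma_x$. If $\Sigma$ is a great sphere we are done, so assume it is not. No node is convex, and each center is a positive combination of its neighbors. Hence:
\begin{itemize}
\item[(S)] No form vanishes at a point of $\Sigma$ and is negative on a punctured neighborhood of that point in $\Sigma$.
\end{itemize}

\paragraph{Step 1: Level curves.}
In some plane $b$, choose a great circle that avoids the nodes and crosses $C_b$ in just two points. Near each of them $\Sigma$ consists of two triangles on opposite sides of $b$, so every nearby great circle also meets $\Sigma$ in just two points. Fix a generic one, $m$. We may assume that $m$ meets $\Sigma$ in the interiors of two triangles, that no great sphere contains both $m$ and an edge of $\Sigma$, and that distinct great spheres spanned by triangles of $\Sigma$ meet $m$ in distinct points.

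Write $\bb R^4=\spn(m)\oplus\spn(m)^\perp$. Each point off $m$ is a positive multiple of a unique vector $(p,\cos t,\sin t)$, with $p=(p_1,p_2)\in\spn(m)$. For a vertex $v$ of the triangulation, let $n_v$ be the number of segments leaving $v$ in the level set of $t|_\Sigma$. This is the number of sign changes, around the link of $v$, of a form vanishing on $m$ and $v$. So $n_v\ge2$ by (S). A triangle contributes three to $\sum n_v$ if it meets $m$, and one otherwise. If there are $V$ vertices and $F$ triangles, then
\[
\sum_v n_v=F+4=2V.
\]
Thus $n_v=2$ for all $v$.

\paragraph{Step 2: An angle function.}
Orient $\Sigma$, and direct the level curves so that $t$ increases to their left. In the $p$-coordinates, the level segments in a triangle $\Delta$ all have the same unit direction $\xi(\Delta)$, which spans $\spn(\Delta)\cap\spn(m)$. Since $\Sigma$ is embedded, adjacent triangles do not have opposite directions. So there is a turning angle in $(-\pi,\pi)$ from one to the other.

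Near any $z\in\Sigma\setminus m$, the surface is a cone in the affine coordinates
\[
\bigl(p/\cos(t-t(z)),\ \tan(t-t(z))\bigr).
\]
Extend this cone to infinity, and cut it where the last coordinate is $1$ and where it is $-1$. By Step 1, each of these two \emph{sections} is an embedded polygonal path, which begins in the incoming level direction at $z$ and ends in the outgoing one. By (U) they have the same total turning. Hence the turning angles around each vertex add up to zero. As $\Sigma$ is simply connected, there is a real function $\theta$ on the triangles such that $\xi=(\cos\theta,\sin\theta)$ and the difference of $\theta$ across an edge is the turning angle.

The antipodal map reverses the orientation of $\Sigma$ and sends $(p,t)$ to $(-p,t+\pi)$, so $\xi(-\Delta)=\xi(\Delta)$. Therefore $\theta(-\Delta)-\theta(\Delta)$ is constant, and the constant must be zero. By the choice of $m$, triangles with equal $\theta$ lie in the same great sphere. In particular $\theta$ is not constant.

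Rotate the $p$-coordinates and normalize so that $\max\theta=0$. Let $\Omega$ be the union of the triangles with $\theta=0$, and let $\Pi$ be the great sphere containing them. The following is proved in the appendix.

\begin{prop}\label{local}
Let $z\in\Sigma\setminus m$, and suppose one of the two level segments at $z$ lies in $\Omega$. Then one of the following holds.
\begin{enumerate}
\item[(a)] $\Omega$ contains a neighborhood of $z$ in $\Sigma$.
\item[(b)] The other level segment does not lie in $\Pi$. Near $z$, the surface lies weakly on one side of $\Pi$, and meets $\Pi$ in a sector of angle at least $\pi$ which is contained in $\Omega$.
\end{enumerate}
\end{prop}

\paragraph{Step 3: A lune.}
Use $(p_1,t)$ as coordinates on $\Pi$. The great circles of $\Pi$ that miss $m$ are the graphs of the functions $p_1=A\cos t+B\sin t$, which we call sinusoids. Choose a generic level $t_0$ meeting $\Omega$, and a maximal level segment $\alpha(t_0)\le p_1\le\beta(t_0)$ in $\Omega$. Suppose first that it is bounded.

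Case (a) holds at interior points of the segment and case (b) at its ends. So we can follow the segment continuously as $t$ varies, as long as $\alpha(t)<\beta(t)$. The functions $\alpha$ and $\beta$ are piecewise sinusoids. By the angle condition in (b), $\alpha'$ can only jump down and $\beta'$ can only jump up.

Let $\tilde\alpha,\tilde\beta$ be the sinusoids agreeing with $\alpha,\beta$ near $t_0$. Let $I\ni t_0$ be the open interval of length $\pi$ on which $\tilde\alpha<\tilde\beta$. The difference $\beta-\tilde\beta$ is a sum of positive multiples of $\sin\abs{t-t_j}$, taken over the jumps $t_j$ between $t_0$ and $t$, and the same is true of $\tilde\alpha-\alpha$. Hence the segment persists throughout $I$, and
\[
\alpha\le\tilde\alpha<\tilde\beta\le\beta\quad\text{on }I.
\]
So the open lune $\Lambda=\{t\in I,\ \tilde\alpha<p_1<\tilde\beta\}$ lies in the interior of $\Omega$. Call its tips $\pm y$.

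If the segment were unbounded, it would end in a triangle meeting $m$, and would stay unbounded as $t$ varies. The same comparison would then put a hemisphere of $\Pi$ in $\Sigma$. By symmetry $\Sigma=\Pi$, which we have excluded.

\paragraph{Step 4: The sides of the lune.}
Applying Step 3 to $\min\theta$, after a reflection, gives another lune $\Lambda'$ with tips $\pm y'$. The sets $\Lambda\cup-\Lambda$ and $\Lambda'\cup-\Lambda'$ are disjoint, since $\theta$ takes different values on them. Each of them, with its tips, is a union of infinitely many great circles contained in $\Sigma$. Any two antipodally symmetric simple closed curves on $\Sigma$ intersect. If $y\ne\pm y'$, we could choose a circle of the first family avoiding $y'$ and one of the second avoiding $y$, and these would be disjoint. So $y=\pm y'$.

This applies with any generic $t\in I$ in place of $t_0$. Therefore every sinusoidal piece of $\alpha$ or $\beta$ over $I$ lies on a great circle through $y$. Two different such circles meet only at $\pm y$, so $\alpha=\tilde\alpha$ and $\beta=\tilde\beta$ on $I$.

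Let $\gamma$ be one of the two open semicircles bounding $\Lambda$. Near each point $z\in\gamma$, the surface lies on one side of $\Pi$ and meets $\Pi$ in a half-plane bounded by $\gamma$. Tilting $\Pi$ slightly about $\gamma$, we get a form that vanishes on $\gamma$ and is negative on $\Sigma\setminus\gamma$ near $z$.

Suppose no plane of $\mc A$ contains $\gamma$. Take for $z$ the intersection of $\gamma$ with a plane not through $y$. Then $z$ lies on a chord, and our form is negative along every chord leaving $z$. So $z$ is a node, and it is convex. This is a contradiction.

Thus $\gamma$ lies in a plane $b$, and $C_b=\Sigma\cap b$ is the great circle containing $\gamma$. The two sides of $\Lambda$ lie on different great circles, so they give two different planes.
\end{proof}

\subsection{Shortening a family}

The space $X$ is not compact, since one mark may approach a vertex without the others doing so. Tameness prevents this from happening along an orbit.

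\begin{prop}\label{compact}
Let $x_0$ be nonspecial, and apply any sequence of the maps $T_j$ to it. The resulting sequence has a subsequence converging to a nonspecial net.
\end{prop}

\begin{proof}
Concatenate the homotopies to get a path $x_\tau$, $\tau\ge0$. Its null lines are constant. Call a nonzero form a \emph{secant} of a curve if it vanishes at two linearly independent points of the curve. Let $\ell\subset b$ be a line that is not null. Choose an open neighborhood $N$ of a form defining $\ell$ in $b$, whose members are tame for $x_0$ and are not secants of $C_b(x_0)$.

We claim that the set $J$ of times at which $N$ contains a secant of $C_b(x_\tau)$ is empty. It is open, and $0\notin J$. Let $k\in N$ be a secant at time $\tau$, and suppose $k(u)>0$ for some $u\in C_b$. Then $k$ has two independent zeros on an arc of $C_b$ from $u$ to $-u$. A small perturbation of $k$ has signs $+,-,+,-$ along this arc, which contradicts tameness. So $C_b$ is the great circle $k=0$. By Proposition~\ref{moves}(2), $C_b$ is then constant on each component of $J$. Such a component contains its left endpoint, which is impossible.

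Now pass to a subsequence on which $\sigma_x$ is constant and all marks converge. The curves converge to polygons $C_b^\infty$. No member of $N$ is a secant of $C_b^\infty$, since that is an open condition. So $C_b^\infty$ meets a non-null line of $b$ only at its limiting marks.

It remains to see that the limiting sign functions on the lines agree at each vertex $v$. They cannot be opposite there. If one vanishes at $v$, and its line lies in $b$, then $v\in C_b^\infty$, so the functions on all lines of $b$ through $v$ vanish at $v$. Any two planes through $v$ share a line, so all of the functions vanish at $v$. The limit is therefore a net. It has the same null lines as $x_0$, so it is not special.
\end{proof}

\begin{lem}\label{shorten}
For every $\eta>0$ there is an admissible family in which every net has two curves of length less than $2\pi+\eta$.
\end{lem}

\begin{proof}
Let $O$ be the set of nets with two such curves. It is open, contains the special nets, and is mapped into itself by every $T_j$. For a nonspecial net $x_0$, define
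\[
x_k=T_k\dotsm T_2T_1x_{k-1}.
\]
By Proposition~\ref{compact}, this sequence has a nonspecial limit point $y$. The total length $L=\sum_b\len_b$ decreases along the sequence to $L(y)$.

Suppose some $T_j$ moves $y$, and take the least such $j$. Then $L(T_j\dotsm T_1y)<L(y)$. By continuity, $L(x_{k+1})<L(y)$ for some $k$, a contradiction. So $y$ is a saddle net. By Lemma~\ref{saddle} it lies in $O$, and hence so does $x_k$ for large $k$.

Start with any admissible family. The sets of parameters whose nets lie in $O$ after $k$ rounds are open, increase with $k$, and cover the compact space $\abs{\mc E}$. One of them is the whole space.
\end{proof}

\subsection{Flattening a family}

Let $S\subseteq S^3$. We say that a form $h$ on $\spn(S)$ \emph{$\delta$-fits} a net $x$ on $S$ if $x(p)=+$ for all $p\in\Gamma\cap S$ with $h(p)\ge\delta$. We say that $x$ is \emph{$\delta$-flat} on $S$ if some unit form $\delta$-fits it there. This is an open condition on $x$. By Proposition~\ref{length}, a net is $\delta$-flat on a plane $b$ once $\len_b$ is close enough to $2\pi$. Special nets are $\delta$-flat on $S^3$ for every $\delta$.

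Fix distinct planes $b$ and $c$, and put $\ell=b\cap c$ and $w=\abs b+\abs c$. A \emph{$\delta$-pair} $(x,h)$ consists of a net $x$ and a unit form $h$ on $\bb R^4$ which $\delta$-fits $x$ on $b\cup c$ and satisfies $\sign h=x$ on $\ell$. For such a pair and $s\ge\sqrt\delta$, define
\[
x^s=\med\bigl(\sign(h-sw),\ x,\ \sign(h+sw)\bigr),
\]
where the median is taken pointwise in the order $-<0<+$. Put $x^\infty=x$. As $s$ decreases, this sweeps $x$ toward $\sign h$. The next two propositions are proved in the appendix.

\begin{prop}\label{select}
For every $\delta>0$ there is $\delta'>0$ such that the following hold for any continuous family $(x_\lambda)$ over a metric space.
\begin{enumerate}
\item If every $x_\lambda$ is $\delta'$-flat on $S^3$, there is a continuous family of unit forms $h_\lambda$ which $\delta$-fit $x_\lambda$ on $S^3$.
\item If every $x_\lambda$ is $\delta'$-flat on $b$ and on $c$, there is a continuous family of $\delta$-pairs $(x_\lambda,h_\lambda)$.
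\end{enumerate}
\end{prop}

\begin{prop}\label{sweep}
Let $\epsilon>0$, and let $\delta>0$ be sufficiently small. For $\delta$-pairs $(x,h)$ and $s\in[\sqrt\delta,\infty]$, the following hold.
\begin{enumerate}
\item $x^s$ is a net, and it depends continuously on $(x,h,s)$.
\item $x^{\sqrt\delta}$ is $\epsilon$-flat on $S^3$.
\item Let $D$ be a plane or $S^3$. If $x$ is $\delta$-flat on $D$, then $x^s$ is special or is $\epsilon$-flat on $D$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem~\ref{main1}]
List the pairs of distinct planes in some order. We prove the following statement by induction on $j$. For every $\epsilon>0$, there is an admissible family in which each net is $\epsilon$-flat either on $S^3$ or on both planes of some pair after the $j$th. The case $j=0$ follows from Lemma~\ref{shorten}.

Let $\{b,c\}$ be the $j$th pair. Given $\epsilon$, choose $\delta$ by Proposition~\ref{sweep} and then $\delta'\le\delta$ by Proposition~\ref{select}. Take a family satisfying the statement for $j-1$ and $\delta'$. Let $K$ be the set of parameters at which the condition for $j$ and $\delta'$ fails. It is closed, and it lies in the open set $U$ on which $x_\lambda$ is $\delta'$-flat on $b$ and on $c$.

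Choose $\delta$-pairs $(x_\lambda,h_\lambda)$ continuously over $U$. Choose a continuous function $\chi:\abs{\mc E}\to[0,1]$ which is $1$ on $K$ and has support in $U$. Over $U$, replace $x_\lambda$ by $x_\lambda^s$ with $s=\sqrt\delta/\chi(\lambda)$. Scaling $\chi$ to zero shows that the new family is admissible. It has the required property on $K$ by Proposition~\ref{sweep}(2), and elsewhere by Proposition~\ref{sweep}(3). This completes the induction.

After the last pair, Proposition~\ref{select}(1) gives, for any $\delta>0$, an admissible family with a continuous choice of unit forms $h_\lambda$ which $\delta$-fit $x_\lambda$ on $S^3$.

We finish by rounding these forms. Each unit form $k$ has an open neighborhood on which $h(v)>k(v)/2$ for every vertex $v$ with $k(v)>0$. Cover the sphere of forms by finitely many such neighborhoods, belonging to forms $k_i$, and take a subordinate partition of unity $(\chi_i)$. Put $\rho(h)=\sum_i\chi_i(h)k_i$. The forms occurring in this sum never have opposite signs at a vertex, so $\rho(h)\ne0$. Moreover, there is $\delta>0$ such that $\rho(h)(v)>0$ implies $h(v)\ge\delta$ at every vertex $v$. For the family belonging to this $\delta$, we get
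\[
\sign\rho(h_\lambda)\preceq\sigma_{x_\lambda}\qquad\text{for all }\lambda.
\]
So $\mu$ is homotopic to a map factoring through $\iota$, and Proposition~\ref{criterion} applies.
\end{proof}

\subsection{Flips}

\begin{cor}
A $d$-dimensional zonotope with at most $d+4$ generators has a connected flip graph.
\end{cor}

\begin{proof}
The cases $r\le2$ are elementary. For $r=3,4$ the poset $\mc E$ is connected, by \cite{SZ93} and Theorem~\ref{main1}. So it suffices to connect by flips the maximal extensions above a given $\sigma$. The only constraints on filling in the zeros of $\sigma$ come from its null lines.

Suppose the null lines have a common vertex $v$. Using flips, we can move the sign change on each of them independently, subject to keeping the sign at $v$. We can flip $v$ once all the sign changes are next to $\pm v$. This gives connectivity. It covers $r=3$, where there is at most one null line.

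Otherwise $r=4$, and the null lines, which meet pairwise, form a rank three arrangement in a common great sphere. Its flip graph is connected by the previous case. Each of its flips can be carried out in $\mc A$, after first flipping suitable vertices that lie on only one null line.
\end{proof}

\section{Disconnected extension spaces in higher rank}

\begin{thm}\label{main2}
For every $r\ge5$, there is a realizable oriented matroid of rank $r$ whose extension space is disconnected.
\end{thm}

\subsection{A union of components}

\begin{lem}\label{frozen}
Let $W$ be a set of vertices of $\mc A$. Suppose that each $w\in W$ is a positive combination of two other points $w',w''\in W$ on a line through $w$, and that the digraph with arcs $w\to w'$ and $w\to w''$ is strongly connected. Suppose also that no extension vanishes on all of $W$. Then the extensions which are positive on $W$ form a union of components of $\mc E$.
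\end{lem}

\begin{proof}
This set is an upper ideal. Let $\tau$ lie below one of its members, so that $\tau$ is nonnegative on $W$. If $\tau(w)=0$, then $\tau(w')=\tau(w'')=0$, because $\tau$ is the sign of a form on their line. By strong connectivity $\tau$ then vanishes on $W$, which is excluded. So the set is also a lower ideal.
\end{proof}

If some extension $\sigma$ is positive on $W$, then $\sigma$ and $-\sigma$ lie in different components. We now construct $W$, $\sigma$, and $\mc A$, in that order.

\subsection{Construction of $W$}

\begin{prop}
There is a finite nonempty set $A\subset\bb R^r$ with algebraically independent coordinates, and for each $a\in A$ a list $c_1(a),\dots,c_r(a)$ of other elements of $A$, with the following properties.
\begin{enumerate}
\item $a$ is in the interior of the positive cone of $c_1(a),\dots,c_r(a)$.
\item The \emph{blocks} $\{a,c_1(a),\dots,c_r(a)\}$ of different $a$ have at most one common element.
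\item The digraph with arcs $a\to c_j(a)$ is strongly connected.
\end{enumerate}
\end{prop}

\begin{proof}
A sufficiently dense finite subset $A_0$ of the unit sphere has lists satisfying (1). Let $G$ be the $\bb F_2$-vector space with basis $\gamma_{ij}$, indexed by ordered pairs of distinct elements of $A_0$, and put $\gamma_{ii}=0$. For each $(i,g)\in A_0\times G$, take a generic point close to $i$. Its list consists of the points $(j,g+\gamma_{ij})$, with $j$ in the list of $i$.

If the blocks of $(i,g)$ and $(i',g')$ share points over $j\ne j'$, then
\[
\gamma_{ij}+\gamma_{i'j}+\gamma_{ij'}+\gamma_{i'j'}=0.
\]
This forces $i=i'$, and then $g=g'$. So (2) holds. For (3), pass to a minimal nonempty subset closed under taking lists.
\end{proof}

For $a\in A$, write $a=\sum_j\alpha_jc_j$ with $\alpha_j>0$, and put $s_j=\alpha_1c_1+\dotsb+\alpha_jc_j$. For $2\le j\le r$, call
\[
B_j(a)=\spn(s_{j-1},c_j)
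\]
a \emph{beam}, and call the normalizations of $s_{j-1}$, $s_j$, $c_j$ its \emph{joints}. Let $W$ be the set of all joints. The relations $s_j=s_{j-1}+\alpha_jc_j$ express each joint as a positive combination of two others, and the resulting digraph is strongly connected by (3). Each joint lies on at least two beams.

\begin{prop}\label{beams}
Two distinct beams meet only in the span of a common joint, if they have one, and otherwise only in $0$. There are beams $B,B'$ with $B\cap B'=0$ such that $B+B'$ contains no other beam.
\end{prop}

\begin{proof}
Within a block, the first assertion is immediate in the basis $c_1,\dots,c_r$. Any two blocks are projective frames with at most one common point. So the second is in generic position relative to the first, among frames containing that point. Hence a beam of one meets a beam of the other only if both contain the common point, and then only in its span.

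Take $B=B_2(a)$ and $B'=B_r(a)$ for some $a$. Their sum is $\spn(c_1,c_2,s_{r-1},c_r)$. As $r\ge5$, this is a proper subspace, and it contains none of $c_3,\dots,c_{r-1}$. So it contains no other beam of this block. By genericity, it contains no beam of another block.
\end{proof}

\subsection{Construction of $\sigma$ and $\mc A$}

Choose generic points $u\in B$ and $u'\in B'$ in the positive cones of their joints, and put $N=u-u'$. By Proposition~\ref{beams}, $N$ lies in no sum of two beams other than $B+B'$. Choose coordinates $(x,t)\in\bb R^{r-1}\times\bb R$ with $N=(0,1)$, and write a bar for projection to $\bb R^{r-1}$. Each beam $L$ is the graph over $\bar L$ of a form $h_L$, which we extend to $\bb R^{r-1}$. The projected beams meet only in the projections of their intersections, with one exception: $\bar B$ and $\bar B'$ meet in the span of $\bar u=\bar u'$. Since $W$ spans $\bb R^r$, we may assume that the coordinate axes of $\bb R^{r-1}$ are spanned by $\bar u$ and by projections of joints.

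On each beam $L$, choose an odd, positively homogeneous Lipschitz function $g_L$ which has the sign of a form and equals $1$ at the three joints. We also require $g_B(u)=2$ and $g_{B'}(u')=1$. The functions $t-g_L$, regarded as functions on the projected beams, agree on all intersections. Together they give a Lipschitz function on a finite union of great circles. Extend it to an odd, positively homogeneous Lipschitz function $f$ on $\bb R^{r-1}$, and put
\[
\varphi(x,t)=t-f(x).
\]
Then $\varphi=g_L$ on each beam $L$.

Let $K$ be large. The arrangement $\mc A$ consists of the $r-1$ hyperplanes $x_i=0$ and, for each beam $L$, of $r-2$ hyperplanes
\[
t=h_L(x)+K\psi(x),
\]
where the forms $\psi$ are chosen generically among those vanishing on $\bar L$. These $r-2$ hyperplanes intersect exactly in $L$. So the beams are lines of $\mc A$, and the joints are vertices. Call $x_i$ or $\psi$ the \emph{leading form} of the corresponding hyperplane.

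\begin{prop}
For large $K$, the function $\sigma=\sign\varphi$ is an extension of $\mc A$ which is positive on $W$.
\end{prop}

\begin{proof}
Consider a line cut out by $r-2$ independent hyperplanes. Suppose their leading forms are independent. Then the line contains a vector $e=(x,1)$ with $\abs x=O(1/K)$. For large $K$, the function $\varphi$ increases at a rate bounded below in the direction of $e$. Being odd and homogeneous, it has the sign of a form on this line.

Suppose the leading forms are dependent. Each was chosen generically from a subspace, either $\spn(x_i)$ or the annihilator of some $\bar L$. By Rado's theorem \cite{Rad42}, some $k$ of these subspaces have a sum of dimension less than $k$. One of them must be an annihilator, which has dimension $r-3$. Hence $k=r-2$, and all of the subspaces lie in this one annihilator. Distinct beams have distinct projections, so all $r-2$ hyperplanes contain the same beam $L$. The line is then $L$, where $\varphi=g_L$.
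\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
By Lemma~\ref{frozen}, it remains to show that no extension $\tau$ vanishes on $W$. Such a $\tau$ would vanish on all beams. The vertical planes over the coordinate axes of $\bb R^{r-1}$ are lines of $\mc A$, and they all pass through $N$. One of them contains the independent vertices $u$ and $u'$, so $\tau$ vanishes on it, and in particular at $N$. Each of the others contains $N$ and a joint, so $\tau$ vanishes on these too. They contain all vertices of the basis formed by the hyperplanes $x_i=0$ and any one further member of $\mc A$. This contradicts Proposition~\ref{basis}.
\end{proof}

\begin{cor}
There is a $d$-dimensional zonotope with $d+5$ generators whose flip graph is disconnected. There is a $D$-dimensional polytope with $D+6$ vertices whose flip graph of triangulations is disconnected.
\end{cor}

\begin{proof}
Take $r=5$. Each component of $\mc E$ contains a maximal element, and a flip does not leave a component. So the first assertion follows from Section~\ref{sec:tilings}.

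Deleting one hyperplane of $\mc A$ leaves two disjoint beams as lines, so $\mc A$ has no coloop and the $n=d+5$ generators are nonzero. Their Cayley embedding is the vertex set of a polytope with $2n$ vertices and dimension $D=n+d-1$. Its poset of subdivisions is isomorphic to the poset of zonotopal tilings \cite{HRS00}.
\end{proof}

These examples are not in general position. For triangulations, our results leave open the case of $D+5$ arbitrary points.

\section{Appendix}

\subsection{Proof of Proposition~\ref{moves}}

Let $z$ be a convex node of a nonspecial net $x$, and let $h$ be a form witnessing this. No null line passes through $z$, since $h$ cannot be negative at both neighbors of $z$ along a line. Let $\ell$ be a line through $z$, and let $b$ be a plane containing $\ell$. The two neighbors of $z$ on $C_b$ lie strictly on opposite sides of $\ell$, so $h$ is not identically zero on $\ell$.

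Near $z$, the half-disk $h>0$ of $b$ misses $C_b$, so $x$ has constant sign on it. Any two planes through $z$ share a line. Hence either $x=\sign h$ on all lines through $z$, or $x=-\sign h$ on all of them. Replacing $(z,h)$ by $(-z,-h)$ if necessary, we assume the latter.

Define the \emph{height} of a point $p$ near $z$ to be $h(p)/\langle z,p\rangle$. Let $y$ be close to $x$ and let $s$ be close to $0$. On each line through $z$, lower the mark of $y$ near $z$ to height $s$ if it is higher than that, and move the antipodal mark accordingly. Call the result $y_{(s)}$. If $z$ is a vertex, the heights of these marks all have the sign $y(z)$, and they still have a common sign after lowering. So $y_{(s)}$ is a net. It depends continuously on $(y,s)$ and has the same null lines as $y$.

By the proof of Proposition~\ref{length}, a node adjacent to one of these marks is either another such mark or is close to a neighbor of $z$ in $x$. In the second case the form $h-s\langle z,\cdot\rangle$ is negative there. Choose $\delta>0$ and a neighborhood $U$ of $x$ so that all of this holds for $y_{(s)}$ whenever $y\in U$ and $\abs s\le\delta$, and so that $y_{(\delta)}=y$.

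\paragraph{Length and tameness.}
Fix $s$ and a plane $b$. On $C_b(y_{(s)})$, consider a maximal run of these marks at height $s$. It is a straight segment from a point $u$ to a point $u'$, and its neighbors $p$ and $q$ lie strictly below it. Let $\tilde u,\tilde u'$ be the ends of the run after $s$ is decreased slightly.

Suppose $u\ne u'$. The line of $\mc A$ carrying $u$ separates $p$ from $u'$, so $u$ moves into the interior of the angle $puu'$. Similarly $u'$ moves into the interior of the angle $uu'q$. Both motions decrease the length to first order. Suppose instead that $u=u'$. Every line through $u$ in $b$ separates $p$ from $q$, so $p\tilde u\tilde u'q$ is a convex path inside the triangle $puq$. Again the length decreases.

Now fix a form $k$ on $b$. At an end of the run where $k\ne0$, its sign does not change under a small motion. At an end where $k=0$, it acquires a sign that already occurs at one of the two adjacent corners, or stays zero. If $u=u'$ and $k(u)=0$, the points $\tilde u,\tilde u'$ lie in the angle $puq$ in this order. In none of these cases does the number of sign changes of $k$ increase. Tameness is also preserved under limits. It follows that tame forms stay tame throughout the lowering, and that $\len_b$ decreases strictly whenever $C_b$ changes.

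\paragraph{Cutting off.}
For $y$ with $\sigma_y\succeq\sigma_x$, let $d(y)$ be the largest distance between corresponding marks of $x$ and $y$. For small $\epsilon$, the set
\[
U_\epsilon=\{y:\sigma_y\succeq\sigma_x,\ d(y)\le\epsilon\}
\]
lies in $U$ and contains no special net. It is also closed in $X$. To see this, suppose a net $y$ in its closure vanishes at a vertex $v$ with $x(v)\ne0$. Some line through $v$ is not null for $y$, so all nets close to $y$ have a mark close to $v$ on that line. No net in $U_\epsilon$ has such a mark. Hence $\sigma_y\succeq\sigma_x$, and $d(y)\le\epsilon$ by continuity.

Thus $\chi=1-d/\epsilon$ on $U_\epsilon$, extended by zero, is continuous on $X$. Define
\[
T(y)=y_{(\delta-2\delta\chi(y))}\quad\text{for }y\in U_\epsilon,
\]
and $T(y)=y$ otherwise. Scaling $\chi$ gives a homotopy from the identity to $T$ with properties (1)--(3). The map $T$ moves every net in some neighborhood of $x$.

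The nets with a given $\sigma_x$ form an open cell, so $X$ is a finite union of cells and is Lindel\"of. Countably many of these neighborhoods therefore cover all nonspecial nets having a convex node. Let $T_1,T_2,\dots$ be the corresponding maps. \qed

\subsection{Proof of Proposition~\ref{local}}

Rotating the $p$-plane by $\pi$ and reversing the level curves preserves $\theta$. So we may assume that the outgoing segment lies in $\Omega$. Use the affine coordinates of Step 2, translated so that $z=0$ and sheared so that $\Pi=\{p_2=0\}$. This does not change the level directions.

Each of the two sections ends with a ray going to the right along the axis $p_2=0$. All of its segments have $\theta\le0$, and the last has $\theta=0$. Call the maximal terminal part lying on the axis its \emph{tail}. The tail comes from triangles of $\Omega$.

We claim that $p_2>0$ on the section outside its tail. If not, there is a point $u$ outside the tail from which the path leaves strictly upward, and after which it never goes lower than $u$. Replace the part before $u$ by a vertical ray arriving from below. The new path is embedded, so by (U) its total turning is $-\pi/2$. Its turning at $u$ lies in $(-\pi/2,\pi/2)$. Hence the segment leaving $u$ has $\theta\in(0,\pi)$, a contradiction.

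Suppose the incoming level direction lies in $\Pi$. It cannot be opposite to the outgoing one, so the two are equal, and the incoming triangle has $\theta=0$ by (U). That triangle lies in $\Pi$, so both sections begin on the axis. By the claim they are equal to their tails, and (a) holds.

Otherwise, the cone lies in $p_2\ge0$ and meets $\Pi$ exactly in the sector spanned by the two tails. If this sector had angle less than $\pi$, a small perturbation of the form $-p_2$ would violate (S). So (b) holds. \qed

\subsection{Proofs of Propositions~\ref{select} and~\ref{sweep}}

We will use two observations.
\begin{itemize}
\item[(F)] Suppose forms $h_i\to h$ and $k_i\to k$ both $\delta_i$-fit nets $x_i$ on a line or plane of $\mc A$, where $\delta_i\to0$. Then on that line or plane, one of $h,k$ is a nonnegative multiple of the other.
\end{itemize}
Indeed, $hk\ge0$ on the part of $\Gamma$ in question. This suffices for a line, and a plane contains three lines with no common point.
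\begin{itemize}
\item[(M)] On a two-dimensional vector space, let $h$ and $g\ne0$ be forms, let $w$ be a seminorm, and let $s\ge0$. If $h(e)>sw(e)$ and $g(e)\ge0$ for some vector $e$, then $\med(h-sw,g,h+sw)$ has the sign of a nonzero form.
\end{itemize}
Indeed, the median is odd, homogeneous, and positive at $e$. Along an affine line parallel to $e$ and missing $0$, the functions $h\pm sw$ increase strictly from $-\infty$ to $\infty$, while $g$ is increasing or is a nonzero constant. So the median has exactly one zero there.

\begin{proof}[Proof of Proposition~\ref{select}]
Let $S$ be $S^3$ or $b\cup c$, and suppose every $x_\lambda$ is $\eta$-flat on $S$. A form which $\eta$-fits one net also $\eta$-fits all nearby nets. A partition of unity therefore gives a continuous convex combination $h=\sum t_ih_i$ of unit forms that $\eta$-fit, and $h$ itself $\eta$-fits.

At any $p\in\Gamma\cap S$, the numbers $h_i(p)$ are all greater than $-\eta$ or all less than $\eta$. Hence
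\[
\sum_i t_i\abs{h_i(p)}\le\abs{h(p)}+2\eta.
\]
Summing over four fixed independent points $p$ shows that, for small $\eta$, the norm of $h$ is bounded below by a constant depending only on $\mc A$. Normalizing $h$ proves (1).

For (2), we first show that sufficient flatness on $b$ and on $c$ implies $\eta$-flatness on $b\cup c$. Otherwise take a sequence of counterexamples whose fitting unit forms converge to $k_b$ and $k_c$. By (F), there are $\alpha,\beta\ge0$, not both zero, with $\alpha k_b=\beta k_c$ on $\ell$. These two forms glue to a nonzero form on $\bb R^4$. Its normalization $\eta$-fits the nets far out in the sequence, a contradiction.

So we have continuous unit forms $h_\lambda$ which $\eta$-fit on $b\cup c$, with $\eta$ as small as we like. It remains to correct them on $\ell$. Where $\ell$ is not null, let $g_\lambda$ be the unit form on $\ell$ whose sign is $x_\lambda$. Write $h_\lambda|_\ell=\alpha g_\lambda+\beta g_\lambda^\perp$, so that $\alpha>-\eta$ and $\abs\beta<\eta$. Choose a continuous function $d(\lambda)\in[0,1]$ that vanishes exactly on the closed set where $\ell$ is null. Replace $h_\lambda|_\ell$ by
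\[
\bigl(\max(\alpha-\eta,0)+\eta\,d(\lambda)\bigr)g_\lambda,
\]
or by zero where $\ell$ is null, and keep $h_\lambda$ unchanged on the orthogonal complement. The result is continuous, because $h_\lambda|_\ell$ has norm less than $\eta$ near any parameter where $\ell$ is null. It differs from $h_\lambda$ by at most $3\eta$. Normalizing gives the required $\delta$-pairs.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{sweep}(1) and (2)]
We check that $x^s$ is the sign of a form on each line. On $\ell$ it equals $x$.

Suppose another line meets $\ell$ at $\pm e$. If $x(e)=+$, then $h(e)>0=w(e)$, and (M) applies. If $x(e)=0$, then $h(e)=0$, and $x^s$ is zero at $\pm e$ and constant on each open half of the line.

On a line disjoint from $\ell$, the function $w$ is a norm whose unit ball has its corners on $b$ and $c$. For small $\delta$ we have $\sqrt\delta\,w(v)\ge\delta$ at all vertices $v\notin\ell$. So $x=+$ at every corner where $h\ge sw$. If $h>sw$ at some corner, then (M) applies. Otherwise $\abs h\le sw$ on the line, and $x=\sign h$ wherever equality holds, so $x^s=x$ there.

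If $x^s$ were identically zero, we would have $\abs h\le sw$ on $\Gamma$. Then $x$ would vanish on $\ell$ and on a line disjoint from $\ell$, which is impossible. So $x^s$ is a net.

For finite $s$, we have $x^s(p)=+$ exactly when $h(p)>sw(p)$, or when both $x(p)=+$ and $h(p)>-sw(p)$. This is an open condition. It remains open at $s=\infty$, because $x(p)=+$ implies $w(p)>0$ or $h(p)>0$. This proves (1). Since $w\le2$, the form $h$ $3\sqrt\delta$-fits $x^{\sqrt\delta}$ on $S^3$, which proves (2).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{sweep}(3)]
Suppose there are counterexamples $(x_i,h_i,s_i)$ with $\delta_i\to0$, and write $x_i'=x_i^{s_i}$. We may assume that the $s_i$ are finite, and that the unit forms fitting $x_i$ on $D$ converge to $k$. It suffices to find a nonzero form $k'$ on $D$ such that, along a subsequence, $x_i'(p)=+$ eventually for each $p\in\Gamma\cap D$ with $k'(p)>0$. Indeed, since $x_i'$ is a net, this then holds uniformly on compact subsets of $\Gamma\cap\{k'>0\}$.

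\emph{Case 1: $D$ is not a plane containing $\ell$.} Divide $(h_i|_D,s_i)$ by $\abs{h_i|_D}+s_i\ge\sqrt{\delta_i}$, and pass to a limit $(\hat h,\hat s)\ne(0,0)$. The rescaled forms still $\sqrt{\delta_i}$-fit on $D\cap(b\cup c)$. So by (F), $\hat h$ and $k$ are nonnegatively proportional on $D\cap b$ and on $D\cap c$. If they are nonnegatively proportional on $D$, then $\hat h+\hat sw>0$ at every point off $\ell$ where $k>0$, and $k'=k$ works.

Otherwise both forms vanish on $D\cap\ell$, since a nonzero value there would make the two ratios equal. They descend to the two-dimensional quotient of $\spn(D)$ by $\spn(D\cap\ell)$, on which $w$ is a norm. At each corner of its unit ball we have $\hat hk\ge0$. If $\hat h>\hat sw$ at some corner, then (M) gives a form $k'$ with the sign of $\med(\hat h-\hat sw,k,\hat h+\hat sw)$, and this form works. If not, then $\hat h+\hat sw\ge0$, with equality only at corners or along sides of the ball where $k\le0$. So $k'=k$ works.

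\emph{Case 2: $D$ is a plane containing $\ell$.} If $\ell$ is null for $x_i$, then it is null for $x_i'$, so either $x_i'$ is special or $C_D(x_i')=\ell$. This is not a counterexample. So assume that $\ell$ is not null, and that its positive semicircles converge to one with endpoint $y$ and midpoint $e$.

Let $D^+$ be one of the two open halves of $D\setminus\ell$. On $D^+$, the functions $h_i\pm s_iw$ are restrictions of nonzero forms whose sign on $\ell$ is $x_i$. Let $f^\pm$ be limits of their normalizations. The three unit forms $f^-$, $k$, $f^+$ vanish at $y$ and are nonnegative at $e$. Modulo $y$, consider an affine line parallel to $e$ on the side $D^+$. Along it, each of the three is negative before some point of $[-\infty,\infty]$ and positive after that point. Let $k'$ be the form whose point is in the middle.

Wherever $k'\ne0$ on $D^+$, at least two of the three forms have the sign of $k'$, and hence so does $x_i'$ eventually. The same holds on $-D^+$ by symmetry. On $\ell$ we have $x_i'=x_i$, and $k'$ is positive only on the limiting open semicircle. So $k'$ works.
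\end{proof}

\end{document}
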